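\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{metaquestion}[theorem]{Meta-Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Zoff}{Z_{\mathrm{off}}}
\newcommand{\Zon}{Z_{\mathrm{on}}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\UP}{\mathsf{UP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\blank}{{\sqcup}}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}
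\newcommand{\head}{{\triangleright}}
\newcommand{\wild}{{?}}

\title{No Finite Classification of Approximate Counting\\ for Multispin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Deciding a constraint satisfaction problem (CSP) over a fixed finite domain, and counting its solutions exactly, both obey dichotomy theorems with decidable criteria. For approximate counting, Dyer, Goldberg and Jerrum \cite{DGJ10} proved a trichotomy on the Boolean domain. Whether any such classification exists for larger domains has remained open.

We show that, under standard assumptions, none exists. Every $\NP$ search problem with at most one witness per instance is polynomial-time equivalent to approximating a fixed unweighted counting CSP, and also to approximating the partition function of a fixed spin system. Consequently these problems form infinitely many approximation classes unless $\UP\subseteq\BPP$, it is undecidable which of them have an FPRAS unless $\NP=\RP$, and one of them is equivalent to factoring integers. The construction starts from the gap between correlated and independent neighbors that Liu, Mani and Pernice \cite{LMP24} used against Weitz-style reductions. We turn this gap into a test by which a spin system checks the geometry of its input.
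\end{abstract}

\section{Introduction}
Let $\Gamma$ be a finite set of relations on a finite domain. An instance $I$ of the \emph{counting CSP} over $\Gamma$ applies relations from $\Gamma$ to tuples of variables, and $Z_\Gamma(I)$ is its number of satisfying assignments. A weighted counterpart for graphs is the partition function $Z_B(G)$ of a \emph{$q$-spin system} with interaction matrix $B$ (see Definition~\ref{def:spin}). Once $\Gamma$ or $B$ is fixed, the function $Z$ gives rise to three computational tasks.
\begin{enumerate}
\item \textbf{Decision:} Determine whether $Z>0$.
\item \textbf{Exact counting:} Compute $Z$.
\item \textbf{Approximate counting:} Compute $Z$ within a factor $1\pm\eps$.
\end{enumerate}
The first two tasks have been classified completely. Each decision problem is in $\mathsf P$ or $\NP$-complete \cite{Bul17,Zhu20}, and each exact counting problem is solvable in polynomial time or $\#\mathsf P$-hard \cite{BG05,Bul13,DR13}. In both cases an algorithm can tell which alternative holds. By Ladner's theorem \cite{Lad75} there is no such dichotomy for $\NP$ as a whole unless $\mathsf P=\NP$, so these results say that local constraints are too weak to express arbitrary computational problems. Much work has sought the same conclusion for the third task \cite{DGGJ04,DGJ10,BDGJM13,CDG15,GJ15,GGJ16}.

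\begin{metaquestion}\label{mq}
Can the complexity of approximate counting be classified for all counting CSPs, or for all spin systems?
\end{metaquestion}

For two spins the evidence is encouraging. Every Boolean counting CSP is tractable, or equivalent to counting independent sets in bipartite graphs ($\#\mathrm{BIS}$), or equivalent to $\#\mathrm{SAT}$ \cite{DGJ10}. For the hardcore model, and for antiferromagnetic $2$-spin systems in general, a phase transition on trees separates the tractable cases from the $\NP$-hard ones \cite{Wei06,Sly10,LLY13,SS14}.

For more spins, the general classifications assume that the input may apply arbitrary external fields \cite{CDG15,GJ15}. Without that assumption, no classification has been proved or ruled out. Our results say, informally:
\begin{quote}\itshape
Approximate counting for multispin systems expresses every search problem with unique solutions, so it is no easier to classify than those problems are.
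\end{quote}

\subsection{Background and Main Results}
\paragraph{Notation.} Graphs are finite and simple, and no bound is placed on their degrees. An FPTAS is a deterministic algorithm that approximates $Z$ within a factor $1\pm\eps$ in time polynomial in the input size and $1/\eps$. An FPRAS is the randomized analogue. We compare counting problems by the approximation-preserving (AP) reductions of \cite{DGGJ04}. These are randomized polynomial-time oracle algorithms that turn an approximation scheme for one problem into an approximation scheme for another.

\begin{definition}\label{def:spin}
For a symmetric nonnegative $q\times q$ matrix $B$ and a graph $G=(V,E)$, let
\[
Z_B(G)=\sum_{\sigma:V\to[q]}\ \prod_{uv\in E}B_{\sigma(u),\sigma(v)}.
\]
\end{definition}

\begin{definition}
An \emph{$\NP$ relation} is a polynomial-time decidable set $R$ of pairs $(y,w)$ of binary strings with $|w|\le\poly(|y|)$. We call $w$ a \emph{witness} for $y$. The relation is \emph{unambiguous} if no $y$ has two witnesses. In that case $f_R(y)$ denotes the witness for $y$, or $\bot$ if there is none.
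\end{definition}

The languages $\{y:f_R(y)\neq\bot\}$ form the class $\UP$. The assumption $\UP\not\subseteq\BPP$ holds if, for example, factoring has no randomized polynomial-time algorithm. Two modest forms of Meta-Question~\ref{mq} are the following.

\begin{question}\label{q:main}
Do the problems $Z_\Gamma$, or the problems $Z_B$, fall into finitely many classes under AP-reductions? Is there an algorithm that decides from $\Gamma$, or from $B$, whether an FPRAS exists?
\end{question}

We answer both parts through one unconditional theorem.

\begin{theorem}\label{t:main}
For every unambiguous $\NP$ relation $R$ there are a finite set $\Gamma$ of binary relations on a finite domain and a symmetric nonnegative integer matrix $B$ such that, for both $Z=Z_\Gamma$ and $Z=Z_B$:
\begin{enumerate}
\item[(a)] $f_R$ is computable in polynomial time, given an oracle that approximates $Z$ within a factor $2$;
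\item[(b)] $Z$ has an FPTAS on all inputs, given an oracle for $f_R$.
\end{enumerate}
\end{theorem}

The next three corollaries are proved in Appendix~\ref{app:cons}. We state them for matrices $B$. Each also holds for sets $\Gamma$ of binary relations.

\begin{corollary}\label{c:chain}
If $\UP\not\subseteq\BPP$, there are matrices $B_1,B_2,\dots$ such that for every $i$, the problem $Z_{B_i}$ has no FPRAS, $Z_{B_{i+1}}$ AP-reduces to $Z_{B_i}$, and $Z_{B_i}$ does not AP-reduce to $Z_{B_{i+1}}$.
\end{corollary}

\begin{corollary}\label{c:undec}
From a Turing machine $\mathcal M$ one can compute a matrix $B$ such that $Z_B$ has an FPTAS if $\mathcal M$ runs forever on the empty input, and $Z_B$ is $\NP$-hard to approximate otherwise. Hence, unless $\NP=\RP$, it is undecidable whether $Z_B$ has an FPRAS.
\end{corollary}

\begin{corollary}\label{c:factor}
There is a matrix $B$ such that $Z_B$ has an FPRAS if and only if integers can be factored in randomized polynomial time. A quantum computer can approximate this $Z_B$ within a factor $1\pm\eps$ on every graph in time $\poly(|V|,1/\eps)$.
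\end{corollary}

\paragraph{On Correlated Neighbors.} Liu, Mani and Pernice \cite[Section~2]{LMP24} let a special spin compete with a ferromagnetic block $A$. If the neighbors of a vertex take spins in the block, with joint law $\mu$, the odds against the special spin are $\mathbb E_{\tau\sim\mu}\sum_c\prod_iA_{c,\tau(i)}$. They observe that this quantity is maximized at monochromatic configurations. A mixture of these configurations therefore attains a value that no product measure with the same marginals can reach. This is the source of their nonconvexity result.

Take two neighbors with uniform marginals, and let $A$ be the $N\times N$ identity matrix. The quantity is then $1$ for perfectly correlated neighbors and $1/N$ for independent ones. So a random color copied along a walk charges a factor $1/N$ when the walk fails to close. We use this to check that the input has the shape of a computation table.

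As in \cite{LMP24}, the spins that do the checking compete with special spins. On connected inputs we get $Z=\Zoff+\Zon$, where $\Zoff$ is an explicit product. The two terms are tuned to tie on a correct table with an accepting computation, and each defect lowers $\Zon/\Zoff$ by a constant factor.

The main difficulty is that a constant factor is a small penalty. One defect in an ordinary table can create exponentially many spurious solutions, which an oracle for $f_R$ does not help us to count. We therefore give every entry of the table its own copy of the table, which certifies the value of that entry. A defect then frees only a bounded number of values.

\subsection{Prior Works}
Dyer, Goldberg, Greenhill and Jerrum \cite{DGGJ04} identified the three classes that appear in the Boolean trichotomy \cite{DGJ10}. They also studied bipartite $q$-colorings, which have been viewed as candidates for an infinite hierarchy of counting CSPs; see \cite{BZ20}. We know of no earlier proof of such a hierarchy from a standard assumption. The closest result is due to Bordewich \cite{Bor11}, who found infinitely many approximation classes in $\#\mathsf P$ assuming $\NP\ne\RP$. His problems come from diagonalization and are not counting CSPs.

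When all unary weights are available, general classifications exist \cite{BDGJM13,CDG15,GJ15}. In particular, Chen et al.\ \cite{CDG15} give a decidable trichotomy for binary constraints on every finite domain. Corollaries~\ref{c:chain} and~\ref{c:undec} show that both features of their theorem depend on the unary weights. For exact counting, decidability persists even with complex weights \cite{LM26}.

Galanis, Goldberg and Jerrum \cite{GGJ16} proved that approximately counting $H$-colorings is $\#\mathrm{BIS}$-hard when the graph $H$ has no trivial component. Goldberg, Kelk and Paterson \cite{GKP04} had noticed that a large trivial component can hide a hard one and make the problem easy. Our term $\Zoff$ hides $\Zon$ in the same way, except on nearly correct tables.

Feder and Vardi \cite{FV98} encoded computation tables to show that several logics slightly stronger than CSPs have no dichotomy. Our wires exclude cycles by repeated halving, in the spirit of the pyramids that Fraigniaud, G\"o\"os, Korman and Suomela \cite{FGKS13} attach to computation tables. Forcing labels by attaching a fixed core is a standard device for graph homomorphisms \cite{HN04}.

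\section{Proof of Theorem~\ref{t:main} for Counting CSPs}\label{sec:csp}
We prove a more precise statement. A binary string \emph{matches} a pattern $u\in\{0,1,\wild\}^*$ if it arises from $u$ by replacing each $\wild$ with a bit.

\begin{theorem}\label{t:tech}
From a polynomial-time verifier for an $\NP$ relation $R$ one can compute $\Gamma$ and $B$, of the form in Theorem~\ref{t:main}, such that for both $Z=Z_\Gamma$ and $Z=Z_B$:
\begin{enumerate}
\item[(a)] given $y$, $u$ and an oracle that approximates $Z$ within a factor $2$, one can decide in polynomial time whether $y$ has a witness matching $u$;
\item[(b)] if $R$ is unambiguous, then $Z$ has an FPTAS given an oracle for $f_R$.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:main} follows, since (a) lets us find the length of the witness and then its bits.

Note that $Z$ is multiplicative over connected components. By taking disjoint copies, we may assume that the oracle in (a) has any fixed accuracy. In (b) it suffices to treat connected inputs. For these we will write $Z=\Zoff\cdot(1+\rho)$, with $\Zoff$ computable exactly and $\rho=\Zon/\Zoff\geq0$. It is then enough to estimate $\rho$ with additive error $\eps$.

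Both halves of the theorem pass through the following intermediate model.

\begin{definition}
A \emph{scheme} is a finite set of \emph{types}. Each type $t$ has a finite set $Q_t$ of \emph{states}, a positive integer $c_t$, and its own set $P_t$ of at most five \emph{ports}. Each port is an in-port or an out-port. For every out-port $p\in P_t$ and in-port $p'\in P_{t'}$ the scheme specifies a relation $E_{p,p'}\subseteq Q_t\times Q_{t'}$, possibly empty.

A \emph{network} $X$ consists of nodes $x$ with types $t(x)$, and of \emph{links}. A link joins an out-port of a node to an in-port of a node, and each port of each node is in at most one link. A port in no link is \emph{open}. A \emph{solution} assigns states to the nodes so that every link satisfies its relation. We set
\[
W(X)=\frac{\#\{\text{solutions of }X\}}{\prod_xc_{t(x)}}.
\]
A \emph{pinning} $\beta$ assigns states to the nodes that have an open port. We define $W(X\mid\beta)$ by the same formula, counting only solutions that extend $\beta$. A network is \emph{simple} if its links form a simple graph on the nodes.
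\end{definition}

\begin{proposition}\label{p:net}
From a verifier for $R$ one can compute a scheme and an integer $K\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] Given $y$ and $u$, one can build in polynomial time a connected simple network $X_{y,u}$ without open ports such that $W(X_{y,u})$ is the number of witnesses for $y$ matching $u$.
\end{enumerate}
If $R$ is unambiguous, then for every network $X$ with $d$ open ports:
\begin{enumerate}
\item[(ii)] $W(X)\le K^d$;
\item[(iii)] for every pinning $\beta$, one can compute $W(X\mid\beta)$ with additive error $\eps$ in time $\poly(|X|,2^d,1/\eps)$, given an oracle for $f_R$.
\end{enumerate}
\end{proposition}

We first derive the statement about $\Gamma$. The rest of this section proves the proposition.

\begin{proof}[Proof of Theorem~\ref{t:tech} for $Z_\Gamma$]
Let $M=(2K)^3$. The domain consists of \emph{active} values $(t,s,\nu)$ and \emph{special} values $(t,j,\nu)$. Here $t$ is a type, $s\in Q_t$, $j\in[c_tM^{|P_t|}]$ and $\nu:P_t\to[M^2]$. For every out-port $p\in P_t$ and in-port $p'\in P_{t'}$, the set $\Gamma$ has one relation, which consists of
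\begin{itemize}
\item the active pairs $((t,s,\nu),(t',s',\nu'))$ with $(s,s')\in E_{p,p'}$ and $\nu(p)=\nu'(p')$, and
\item the special pairs $((t,j,\nu),(t',j',\nu'))$ with $\nu(p)=\nu'(p')=1$.
\end{itemize}

Consider a connected instance with at least one constraint. Its constraints prescribe a type $t(x)$ for every variable $x$, and $Z_\Gamma=0$ if these prescriptions conflict. Otherwise form the \emph{port graph}. Its vertices are the pairs $(x,p)$ with $p\in P_{t(x)}$, and each constraint gives an edge between the two ports it names. Suppose this graph has $n$ vertices, $n_1$ isolated vertices and $n_2$ components. Let $S$ be the number of assignments of states that satisfy the relations $E_{p,p'}$ of all constraints. A satisfying assignment is entirely special or entirely active, and the two cases contribute
\[
\Zoff=M^{n+2n_1}\prod_xc_{t(x)},\qquad \Zon=M^{2n_2}S.
\]

Let $X$ be the network on the variables whose links are the two-vertex components of the port graph, and let $d$ be its number of open ports. The remaining constraints involve only nodes with an open port. Therefore
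\[
\rho=M^{2n_2-n-2n_1}\sum_\beta W(X\mid\beta),
\]
where $\beta$ ranges over the pinnings that satisfy the remaining constraints. A component with $v$ vertices contributes $-1$ to the exponent if $v=1$, contributes $0$ if $v=2$, and contributes $2-v\le-v/3$ if $v\ge3$.

Suppose $R$ is unambiguous. Then (ii) gives $\rho\le M^{-d/3}K^d=2^{-d}$. If $2^{-d}\le\eps$, we estimate $\rho$ by $0$. Otherwise there are only $\poly(1/\eps)$ pinnings, and we apply (iii) to each. This proves (b). For (a), turn each link of $X_{y,u}$ into a constraint. Then $\rho=W(X_{y,u})$, which is $0$ if there is no matching witness and at least $1$ otherwise.
\end{proof}

\subsection{The Scheme}
\paragraph{The computation.} We may assume that the verifier is a deterministic one-tape machine. It starts on a blank square to the left of $y\,\$\,w$, never moves left of that square, accepts only on that square, and idles after halting. Let $\Sigma$ consist of the tape letters, the pairs (machine state, tape letter), and two end markers $\lend,\rend$. Write $\blank$ for the blank and $\head$ for the pair (initial state, $\blank$). A symbol is \emph{accepting} if it contains the accepting state.

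Let $\Phi:\Sigma^3\to\Sigma$ be the usual rule giving the next content of a square from its own content and that of its two neighbors. The rule never changes or creates an end marker, and a head that steps onto an end marker disappears. Suppose that $m$ consecutive terms of a sequence $(z_i)$ read $\lend\,\head\,y\,\$\,w\,\blank\cdots\blank\,\rend$, and that all later terms obey
\begin{equation}\label{e:rec}
z_i=\Phi(z_{i-m-1},z_{i-m},z_{i-m+1}).
\end{equation}
Then the sequence lists the successive configurations of the verifier for as long as the head stays between the markers. In particular, an accepting symbol can be produced only if $(y,w)\in R$.

\paragraph{Tests.} There are three sorts of links, called $a$, $b$ and $e$. In any network, the links of one sort define an injective partial map on the nodes, which we denote by the same letter. A node $x$ may carry one of three tests. Each test asks that a certain walk from $x$ exist and return to $x$.
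\[
\begin{array}{c|l|l}
\text{test}&\text{steps, in order}&\text{equivalent identity}\\\hline
T_0&a^{-1},\,a^{-1},\,b^{-1}&bx=a^{-2}x\\
T_1&a^{-1},\,b,\,a,\,b^{-1}&bx=aba^{-1}x\\
T_2&a^{-1},\,a^{-1},\,b,\,a,\,b^{-1}&bx=aba^{-2}x
\end{array}
\]
Let $\ell_j=j+3$ be the length of $T_j$, and call its steps $g_{j,0},\dots,g_{j,\ell_j-1}$. A \emph{slot} is one of the twelve pairs $(j,i)$ with $i\in\mathbb Z/\ell_j\mathbb Z$.

\paragraph{Words.} In a \emph{table word}, each letter records a symbol, possibly a test, and whether the position is \emph{marked}. We require the following for some $p\ge2$.
\begin{itemize}
\item The first $2p$ symbols form a word in $\blank^+\,\lend\,\head\,\{0,1\}^*\,\$\,\{0,1,\wild\}^*\,\blank^*\,\rend$. The next symbol is $\circ$, and all later symbols are $\bullet$.
\item Position $3$ carries $T_0$, positions $5,7,\dots,2p+1$ carry $T_2$, and all later positions carry $T_1$. The other positions carry no test.
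\item Exactly one position is marked.
\end{itemize}
A \emph{wire word} uses a separate alphabet and has length at least $3$. Its first letter, and no other, is \emph{root}. Position $3$ carries $T_0$, all later odd positions carry $T_2$, and the other positions carry no test.

Table words and wire words together form a regular language. Fix a finite automaton for it in which every transition lies on an accepting run.

\paragraph{Types and states.} A type consists of a transition of the automaton, a set of ports and a set of slots. A node is a \emph{cell} or a \emph{wire node} according to the letter of its transition. We allow all choices that satisfy these conditions.
\begin{itemize}
\item A wire node has an out-port of sort $e$, and a cell has an in-port of sort $e$. Besides this, a node has at most one in-port and at most one out-port of each of the sorts $a$ and $b$.
\item If there is no in-port of sort $a$, the transition starts in the initial state. If there is no out-port of sort $a$, it ends in an accepting state of the automaton.
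\item The slot $(j,0)$ is present exactly when the letter carries $T_j$. If the slot $(j,i)$ is present, then so is the port needed to take the step $g_{j,i}$.
\end{itemize}

Let $N=4|\Sigma|^8$. We set $c_t=N$ if $t$ carries a test, and $c_t=1$ otherwise. A state consists of a \emph{color} in $[N]$ for each slot, together with \emph{data}. The data of a wire node is a \emph{value} $z\in\Sigma$. The data of a cell is a triple $(z^-,z,z^+)\in\Sigma^3$, whose middle entry is its value.

The data of a cell is restricted as follows. If its symbol lies in $\Sigma$, then $z$ equals that symbol. The symbol $\wild$ requires $z\in\{0,1\}$, and $\circ$ requires $z=\lend$. If there is no in-port of sort $a$, then $z^-=\blank$. If there is no out-port of sort $a$, then $z^+=\blank$ and $z$ is accepting.

\paragraph{Relations.} A link is \emph{legal} if its two ports have the same sort and the following hold.
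\begin{itemize}
\item An $a$-link joins consecutive transitions. A $b$-link joins two cells or two wire nodes. An $e$-link from a root ends at a marked cell.
\item If an endpoint $x$ has the slot $(j,i)$, and the step $g_{j,i}$ leads from $x$ along the link to $x'$, then $x'$ has the slot $(j,i+1)$. We then draw an \emph{arc} from the first of these slots to the second.
\end{itemize}
Legality depends only on the types and ports involved. Illegal links get the empty relation. The relation of a legal link from $x$ to $x'$ requires equal colors at the two ends of each of its arcs. It also imposes these conditions on data.
\begin{itemize}
\item If $x$ is a wire node, then $x$ and $x'$ have the same value.
\item For an $a$-link between cells, $z(x)=z^-(x')$ and $z^+(x)=z(x')$.
\item For a $b$-link from a cell with symbol $\circ$ or $\bullet$, we have $z(x)=\Phi(z^-(x'),z(x'),z^+(x'))$.
\end{itemize}

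\subsection{Proof of Proposition~\ref{p:net}}
A network with an illegal link has no solutions, so let $X$ be a network whose links are all legal. Suppose it has $d$ open ports and that $F$ of its tests fail. Call a node \emph{bad} if it has an open port or its test fails. There are at most $d+F$ bad nodes. Colors and data are constrained separately, so we count them separately. The first lemma is the comparison of correlated and independent colors from the introduction.

\begin{lemma}\label{l:colors}
The number of valid colorings, divided by $\prod_xc_{t(x)}$, is at most $N^{12d-F/2}$. It equals $1$ if $d=F=0$.
\end{lemma}
\begin{proof}
Each slot has at most one outgoing arc and at most one incoming arc. So the arcs split the slots into paths and cycles, and each of these receives one free color. A path ends at a slot whose next step uses an open port, so there are at most $12d$ paths.

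Let $\tau$ be the number of tests, so that $\prod_xc_{t(x)}=N^\tau$. A cycle of slots $(j,\cdot)$ has length divisible by $\ell_j$. If its length is $\ell_j$, it corresponds to one successful test, and every successful test arises in this way. Otherwise it contains the slots $(j,0)$ of at least two nodes, whose tests fail. The number of paths and cycles is thus at most $12d+(\tau-F)+F/2$, and it equals $\tau$ if $d=F=0$.
\end{proof}

A \emph{chain} is a connected component of the $a$-links, so it is a directed path or cycle. The letters read along any directed walk in a chain form a factor of a table word or a wire word. Hence a chain contains at most one marked cell, and a chain with a marked cell is a path.

\begin{lemma}\label{l:table}
Let $R$ be unambiguous. If a chain has a marked cell and no bad node, then that cell has the same value in all solutions of $X$. If a solution exists, this value can be computed in polynomial time given $f_R$.
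\end{lemma}
\begin{proof}
Let the chain be $x_1,\dots,x_L$. It has no open port, so it spells a table word. Let $p$, $y$ and $u$ be the parameter, the input and the pattern in that word. Put $m=p+1$.

The test $T_0$ gives $bx_3=x_1$. By induction, the tests $T_2$ give $bx_{2i+1}=x_i$ for $i\le p$. The tests $T_1$ then give $bx_i=x_{i-m}$ for all $i\ge2p+1$. So in every solution the values $z_i=z(x_i)$ obey \eqref{e:rec} for $i\ge2p+1$.

Since $z_{2p+1}=\lend$, we have $z_p=\lend$. Thus the $m$ values $z_p,\dots,z_{2p}$ read $\lend\,\head\,y\,\$\,w\,\blank\cdots\blank\,\rend$ for some $w$ matching $u$. The value $z_L$ is accepting, so $w=f_R(y)$. This determines every $z_i$.
\end{proof}

A \emph{wire} is a connected component of the $a$-links and $b$-links between wire nodes. All nodes of a wire have the same value in a solution.

\begin{lemma}\label{l:wire}
A wire without bad nodes is linked to a marked cell.
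\end{lemma}
\begin{proof}
Suppose that some chain in the wire is a cycle, and take a shortest one. Its nodes alternate between carrying $T_2$ and carrying no test. Let its length be $2\ell$, and let $x_i=a^{2i}x_0$ be its nodes with a test. The tests give $bx_i=abx_{i-1}$, so $a^\ell(bx_0)=bx_0$. Hence $bx_0$ lies on a shorter cycle in the same wire, a contradiction.

So every chain in the wire is a path. Its first node has no open port and is therefore a root. The $e$-link of this root ends at a marked cell.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:net}]
We start with (ii) and (iii). Guess the data of every bad node, and the value of every marked cell whose chain contains a bad node. There are at most $|\Sigma|^{4(d+F)}$ guesses.

Each guess extends to at most one valid assignment of data. Indeed, Lemma~\ref{l:table} gives the values of the other marked cells. Lemma~\ref{l:wire} then gives the value of every wire without a bad node, and the values of the other wires were guessed. Each cell that is not bad takes its value from a wire. Its entries $z^\pm$ are blank or are the values of its neighbors. Given $f_R$, we can compute this extension and check it in polynomial time.

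Put $K=N^{12}|\Sigma|^4$. With Lemma~\ref{l:colors} we obtain
\[
W(X)\le N^{12d-F/2}\,|\Sigma|^{4(d+F)}=K^d\,2^{-F},
\]
which proves (ii). For (iii), compute $F$ and return $0$ if $K^d2^{-F}\le\eps$. Otherwise $2^F<K^d/\eps$, so we can try all guesses in the allowed time. This counts the valid assignments of data that agree with $\beta$. The colorings that agree with $\beta$ are counted directly from the paths and cycles of slots.

For (i), let $T\ge1$ be a polynomial bound on the running time of the verifier for $y$ and witnesses of length $|u|$. Let $m$ be the length of $\lend\,\head\,y\,\$\,u\,\blank^T\,\rend$, and put $p=m-1$ and $L=p+Tm+1$. Prefix this word by $p-1$ blanks, and extend it to length $L$ by $\circ\bullet\cdots\bullet$. Take $L$ chains with these symbols, and mark the $i$th cell of the $i$th chain. Give each chain the tests of a table word and the $b$-links found in the proof of Lemma~\ref{l:table}.

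Next take $L$ chains spelling the wire word of length $L$, each with $b$-links from position $2j+1$ to position $j$ for all $j\ge1$. Link the nodes of the $i$th wire bijectively to the $i$th cells of the $L$ tables, with the root linked to the marked one. Give each node the ports it uses, its transition in an accepting run, and the slots in which the walks of the tests visit it.

The resulting network $X_{y,u}$ is connected and simple. Its links are legal, and $d=F=0$. The wires force all tables to hold the same values. By \eqref{e:rec}, the valid assignments of data correspond bijectively to the witnesses for $y$ that match $u$. Lemma~\ref{l:colors} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{t:main} for Spin Systems}\label{sec:spin}
An input graph has no types, ports or directions, so the spins must supply them. We represent each node by an $8$-clique. Special spins check the degrees, and a weak ferromagnetic interaction checks that the triangles of each clique close. We first allow a positive rational external field on each spin, and remove the fields at the end. Fix the scheme of Proposition~\ref{p:net}, and let $q_0\ge1$ bound all $|Q_t|$.

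\subsection{The Spin System}
\paragraph{Roles.} A \emph{kind} $\kappa$ consists of a type $t$ and pairwise distinct numbers $\alpha$ and $\alpha_p$ $(p\in P_t)$ in $[26]$. We define a graph $H$, whose vertices are called \emph{roles}.

For each kind, $H$ has a clique $C_\kappa$ on eight roles: one for each port of $t$, one \emph{anchor}, and $n_\kappa=7-|P_t|\ge2$ \emph{inner} roles. One inner role is called the \emph{center}. We join the out-port $p$ of $\kappa$ to the in-port $p'$ of $\kappa'$ by a \emph{link edge} if $\alpha_p=\alpha'$ and $\alpha'_{p'}=\alpha$. A link edge always joins different kinds, and two kinds are joined by at most one edge.

The Mycielski graphs \cite{Myc55} are triangle-free, have unbounded chromatic number, and are vertex-critical: deleting any vertex lowers the chromatic number. Each step of their construction turns a vertex of degree $j$ into vertices of degrees $j+1$ and $2j$, so their number of distinct degrees is also unbounded. Choose such a graph $Y$ for which both numbers exceed $\sum_\kappa|C_\kappa|$. Let $\Lambda$ be $Y$ together with two adjacent vertices that are joined to all of $Y$. Then $\Lambda$ is also vertex-critical.

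We add $\Lambda$ to $H$ and call its vertices \emph{frame} roles. Assign a different degree of $Y$ to each kind $\kappa$, and join the anchor of $\kappa$ to all vertices of $Y$ with that degree. This completes $H$. Let $h=|V(H)|$.

\begin{lemma}\label{l:rigid}
The only $8$-cliques of $H$ are the $C_\kappa$. Every homomorphism $\Lambda\to H$ is an automorphism of $\Lambda$.
\end{lemma}
\begin{proof}
A clique with both frame and non-frame roles has one anchor and at most two vertices of $Y$. Cliques in $\Lambda$ have at most four vertices. No triangle of non-frame roles meets two different $C_\kappa$, because two kinds are joined by at most one edge and the link edges form a bipartite graph. This proves the first statement.

It also shows that each $4$-clique of $H$ is contained in $\Lambda$ or disjoint from it. The graph $\Lambda$ is covered by $4$-cliques that contain its two added vertices. So its image is contained in $\Lambda$ or disjoint from it, and the chromatic number excludes the second case. An endomorphism of a vertex-critical graph is bijective, and hence an automorphism.
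\end{proof}

\paragraph{Weights.} The \emph{target degree} $r(c)$ of a role $c$ is $7$ for inner roles and $8$ for ports and anchors. For frame roles we put $r(c)=9$. Let $\xi,\gamma>0$ be the small absolute constants of Claim~\ref{cl:block} below, with $\xi$ rational. Give an edge of $C_\kappa$ the strength $J=\xi^2$ if it contains the center, and $J=\xi^3$ otherwise.

Suppose $C$ is a graph with a homomorphism to some $C_\kappa$, and let $\mathrm{cen}(C)$ be the number of its vertices mapped to the center. Define
\[
z(C)=\mathop{\mathbb E}_{\sigma\in\{\pm1\}^{V(C)}}\prod_{uv\in E(C)}(1+J_{uv}\sigma_u\sigma_v),\qquad
\psi(C)=z(C)\Bigl(\frac{\lambda^{36}}{z_0}\Bigr)^{\mathrm{cen}(C)}\lambda^{-|V(C)|-|E(C)|}.
\]
Here $\sigma$ is uniform, $\lambda=1+\xi^7/36$ and $z_0=z(C_\kappa)$. Since $8+28=36$, an $8$-clique has $\psi=1$.

Put $\eta=1/(2hq_0K)$. Choose an integer $k$ with $e^{-\gamma k/9}\le\eta$, and put $\Theta=4^{9k+1}$. For integers $j\ge0$ and $r\in\{7,8\}$, let
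\[
g(j)=\sum_{s=6}^9\Theta^{2sj-s^2},\qquad
\pi_r(j)=\frac{g(r)\,\Theta^{2r(j-r)}}{g(j)},\qquad
\pi_*(j)=\frac{\eta\,\Theta^{18j-81}}{g(j)}.
\]
Note that $\eta\Theta^{-81}/4\le\pi_*(j)\le\eta$.

\paragraph{Spins.} There are four \emph{special} spins $s\in\{6,7,8,9\}$. They have fields $\Theta^{-s^2}$ and interactions $\Theta^{2s+2s'}$ among themselves. Their interaction with every other spin is $0$. The other spins are \emph{active}.
\begin{itemize}
\item Each frame role is a spin, with field $\eta\Theta^{-81}$.
\item Let $\kappa$ have type $t$. For each $c\in C_\kappa$, $s\in Q_t$ and $\sigma\in\{\pm1\}^k$ there is a spin $(c,s,\sigma)$. Its field is $g(r)\Theta^{-2r^2}(2\lambda)^{-k}$, where $r=r(c)$. If $c$ is the center, the field has the further factor $(\lambda^{36}/z_0)^k/(n_\kappa!\,c_t)$.
\end{itemize}
Two active spins with roles $c,c'$ have interaction $0$ unless $cc'\in E(H)$. In that case their interaction is $\Theta^{2r(c)+2r(c')}$ times
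\[
\begin{cases}
\mathbf 1[s=s']\,\lambda^{-k}\prod_{i=1}^k(1+J_{cc'}\sigma_i\sigma'_i)&\text{if $c,c'$ lie in the same $C_\kappa$},\\
\mathbf 1[(s,s')\in E_{p,p'}]&\text{if $cc'$ is a link edge from the port $p$ to the port $p'$},\\
1&\text{if $c$ or $c'$ is a frame role}.
\end{cases}
\]

\subsection{Analysis of the Partition Function}
Let $G$ be connected. A configuration of positive weight is entirely special or entirely active. The special ones contribute $\Zoff=\prod_vg(\deg v)$.

The roles of an active configuration form a homomorphism $\varphi:G\to H$. A \emph{block} of $\varphi$ is a connected component of $G[\varphi^{-1}(C_\kappa)]$ for some $\kappa$. The state $s$ is constant on each block. Let $S(\varphi)$ count the assignments of states to blocks that satisfy the relations on all link edges. Summing over the signs $\sigma$ and dividing by $\Zoff$ gives
\begin{equation}\label{e:rho}
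\rho=\sum_\varphi\ \prod_{v\text{ frame}}\pi_*(\deg v)\cdot\prod_{C\text{ block}}w(C)\cdot\frac{S(\varphi)}{\prod_{v\text{ center}}n_{\kappa(v)}!\,c_{t(v)}},
\end{equation}
where
\[
w(C)=\psi(C)^k\prod_{v\in C}\pi_{r(\varphi(v))}(\deg v).
\]
Here and below, degrees are taken in $G$. Call a block \emph{perfect} if it is an $8$-clique in which every vertex has its target degree. A perfect block has $w(C)=1$. The other blocks are controlled by the following estimate, which we prove in Appendix~\ref{app:block}.

\begin{claim}\label{cl:block}
For suitable absolute constants $\xi$ and $\gamma$, every imperfect block satisfies
\[
w(C)\le\exp\Bigl(-\frac{\gamma k}{9}\sum_{v\in C}(1+\deg v)\Bigr).
\]
\end{claim}

Permuting the inner roles in a perfect block does not change the term of $\varphi$ in \eqref{e:rho}. Fix orders on $V(G)$ and $V(H)$, and call $\varphi$ \emph{sorted} if it is increasing on the inner vertices of each perfect block. Then $\rho=\sum_{\varphi\text{ sorted}}\rho_\varphi$, where $\rho_\varphi$ is the term in \eqref{e:rho} without the factors $1/n_\kappa!$ of the perfect blocks. Define the \emph{defect} of $\varphi$ by
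\[
D(\varphi)=\#\{\text{frame vertices}\}+\sum_{v\text{ in an imperfect block}}(1+\deg v).
\]
It is important that the next bound does not depend on the size of $G$.

\begin{lemma}\label{l:list}
There are at most $h^D$ sorted homomorphisms with defect at most $D$. They can be listed in time $h^D\poly(|V(G)|,D)$.
\end{lemma}
\begin{proof}
A \emph{candidate} is an $8$-clique whose vertices have degree at most $8$, with at least two of degree $7$. Candidates are disjoint. Indeed, if two of them shared a vertex, their union would have nine vertices, so they would share seven vertices, all of degree $8$. The candidates of $G$ can be found in polynomial time. Every perfect block is a candidate, and by Lemma~\ref{l:rigid} every candidate is mapped bijectively to some $C_\kappa$.

We reconstruct a sorted $\varphi$ by asking for the roles of vertices outside perfect blocks only.
\begin{enumerate}
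\item Ask for the roles of all vertices that lie in no candidate. This reveals all frame vertices.
\item A candidate with no frame neighbor is not a perfect block, so ask for its roles. For every other candidate, the role of a frame neighbor determines the kind. We now know the kind of every non-frame vertex.
\item Consider a remaining candidate, of kind $\kappa$ and type $t$. If an edge leaves it for a vertex of kind $\kappa$, it is not a block, so ask for its roles. Otherwise each edge leaving it determines the role of its endpoint in the candidate. This role is the anchor, or the unique port joined to the kind at the other end. The candidate is perfect exactly when $|P_t|+1$ edges leave it. In that case sortedness determines its inner roles. In the other case, ask for its roles.
\end{enumerate}
This procedure asks at most $D(\varphi)$ questions, each with $h$ possible answers. We follow all sequences of at most $D$ answers and check each result.
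\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tech} for $Z_B$]
We first prove (b). The perfect blocks of $\varphi$ and the link edges between them form a network $X_\varphi$. An open port of $X_\varphi$ corresponds to an edge into an imperfect block, so there are at most $D=D(\varphi)$ open ports. Moreover,
\begin{equation}\label{e:S}
\frac{S(\varphi)}{\prod_{x\in X_\varphi}c_{t(x)}}=\sum_{(\beta',\beta)}W(X_\varphi\mid\beta).
\end{equation}
Here $\beta'$ assigns states to the imperfect blocks, $\beta$ is a pinning of $X_\varphi$, and the pair must satisfy the relations on all link edges outside $X_\varphi$.

By Proposition~\ref{p:net}(ii), the sum \eqref{e:S} is at most $(q_0K)^D$. By Claim~\ref{cl:block} and $\pi_*\le\eta$, the other factors of $\rho_\varphi$ have product at most $\eta^D$. Hence
\[
\rho_\varphi\le(\eta q_0K)^D=(2h)^{-D}.
\]
By Lemma~\ref{l:list}, the sorted homomorphisms with defect above $D_0$ contribute at most $\sum_{D>D_0}2^{-D}=2^{-D_0}$ to $\rho$.

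Take $D_0=\lceil\log_2(2/\eps)\rceil$ and list the $\poly(1/\eps)$ remaining homomorphisms. For each of them, \eqref{e:S} has at most $q_0^{2D_0}$ terms, which we estimate by Proposition~\ref{p:net}(iii). The imperfect blocks have at most $D_0$ vertices in total, so we compute their weights by brute force. This gives $\rho$ with additive error $\eps$ in polynomial time.

For (a), let $X=X_{y,u}$. It is simple and has maximum degree at most $5$. So we can greedily label its nodes by numbers $\alpha\in[26]$ that differ at distances one and two. The type of a node $x$, its label and the labels of its neighbors define a kind $\kappa(x)$. Build $G$ from a copy of $\Lambda$ and a copy of $C_{\kappa(x)}$ for each node $x$. Add an edge between the two port vertices of each link. Join the anchor of each $x$ to one vertex of $Y$ whose degree in $Y$ is the one assigned to $\kappa(x)$.

By Lemma~\ref{l:rigid}, every homomorphism $G\to H$ restricts to an automorphism of $\Lambda$, which preserves $Y$ and its degrees. It therefore maps the clique of $x$ onto $C_{\kappa(x)}$, with anchor to anchor. Two kinds are joined by at most one edge, so each port vertex also gets its intended role. Conversely, every automorphism of $\Lambda$ extends to exactly one sorted homomorphism. All its blocks are perfect, and $X_\varphi=X$. Thus
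\[
\rho=|\mathrm{Aut}(\Lambda)|\cdot\prod_{v\in\Lambda}\pi_*(\deg v)\cdot W(X_{y,u}).
\]
This is $0$ if there is no matching witness. Otherwise it is at least the positive constant $(\eta\Theta^{-81}/4)^{|V(\Lambda)|}$. This proves (a).

It remains to remove the fields. Scale them by a common denominator, and replace each spin by as many identical copies as its scaled field. Scale the interactions by a common denominator as well. We obtain a symmetric nonnegative integer matrix $B$. The function $Z_B(G)$ differs from the partition function above by a factor $m_1^{|V(G)|}m_2^{|E(G)|}$, where $m_1,m_2$ are the two denominators. Every step of the construction is computable from the verifier.
\end{proof}

\section{Future Directions}
Our matrices are block diagonal, with a block of rank one, and the proof needs an exact tie between $\Zoff$ and $\Zon$. So Theorem~\ref{t:main} does not rule out classifications of narrower families. Joining the two blocks would create local fluctuations in the special phase, and the active phase would have to match them exactly.

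\begin{question}
Does Theorem~\ref{t:main} hold for irreducible matrices $B$? Does it hold for matrices with positive entries?
\end{question}

Our degree test uses edge weights, so it does not apply to colorings by an unweighted undirected graph. In view of \cite{GGJ16}, the natural version for that setting includes $\#\mathrm{BIS}$.

\begin{question}
For every unambiguous $R$, is there a graph $H$ such that approximately counting $H$-colorings is equivalent to the combined task of computing $f_R$ and approximating $\#\mathrm{BIS}$?
\end{question}

Finally, unambiguity is what keeps $\Zon/\Zoff$ bounded. With two witnesses, many copies of a correct table could pay for arbitrarily many defects elsewhere in the input.

\begin{question}
Does the conclusion of Corollary~\ref{c:chain} follow from $\NP\neq\RP$ alone?
\end{question}

\appendix
\section{Consequences of the Main Theorem}\label{app:cons}
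The arguments below use only Theorem~\ref{t:tech}, so they apply to $\Gamma$ as well as to $B$. Whenever we call a randomized subroutine, we first make its error probability negligible by repetition.

\begin{proof}[Proof of Corollary~\ref{c:chain}]
Call an unambiguous relation $R$ \emph{hard} if $f_R$ is not computable in randomized polynomial time. A hard relation exists by assumption. We apply Ladner's delayed diagonalization \cite{Lad75} to it.

Enumerate the clocked randomized polynomial-time oracle algorithms as $\mathcal A_0,\mathcal A_1,\dots$. We define a nondecreasing function $s$ with $s(0)=0$, and put
\[
R'=\{(y,w)\in R:s(|y|)\text{ is even}\}.
\]
Given $s(0),\dots,s(n)$, run $n$ steps of an exhaustive search for a string $y$ with the following property.
\begin{itemize}
\item If $s(n)=2i$: with a trivial oracle, $\mathcal A_i(y)$ outputs $f_{R'}(y)$ with probability below $2/3$.
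\item If $s(n)=2i+1$: with oracle $f_{R'}$, $\mathcal A_i(y)$ outputs $f_R(y)$ with probability below $2/3$.
\end{itemize}
The search computes witnesses and probabilities by brute force. Within $n$ steps it needs $s$ only at arguments up to $n$. Put $s(n+1)=s(n)+1$ if it succeeds, and $s(n+1)=s(n)$ otherwise. Then $s(n)$ is computable in time $\poly(n)$. So $R'$ is an unambiguous $\NP$ relation, and $f_{R'}$ reduces to $f_R$.

Suppose $s$ is eventually constant. Then the corresponding string $y$ does not exist. If the final value is even, then $f_{R'}$ is computable in randomized polynomial time and differs from $f_R$ on finitely many inputs. If it is odd, then $R'$ is finite and $f_R$ has a randomized reduction to $f_{R'}$. Both cases contradict the hardness of $R$.

So $s$ is unbounded and every search eventually succeeds. Hence $R'$ is hard, and $f_R$ has no randomized polynomial-time reduction to $f_{R'}$. Iterating gives relations $R_1=R$, $R_2=R'$, and so on. Let $B_i$ be the matrix of $R_i$. By Theorem~\ref{t:main}, no $Z_{B_i}$ has an FPRAS. By the same theorem, $Z_{B_i}$ AP-reduces to $Z_{B_j}$ exactly when $f_{R_i}$ has a randomized polynomial-time reduction to $f_{R_j}$.
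\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:undec}]
Let $(y,w)\in R$ if $y$ encodes a Boolean formula and a number $n$ in unary, $w$ is a satisfying assignment of the formula, and $\mathcal M$ halts on the empty input within $n$ steps. Apply Theorem~\ref{t:tech} to $R$.

If $\mathcal M$ runs forever, then $R$ is empty. So $R$ is unambiguous, $f_R$ is constant, and part (b) gives an FPTAS. If $\mathcal M$ halts, fix $n$ to be its running time. Then part (a), with $u=\wild\cdots\wild$, decides satisfiability. An FPRAS would give $\NP\subseteq\BPP$ and hence $\NP=\RP$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:factor}]
Let $(y,w)\in R$ if $w$ is the sorted list of the prime factors of $y$, with multiplicity, in a fixed encoding. This is an $\NP$ relation by \cite{AKS04}, and it is unambiguous. Apply Theorem~\ref{t:main}. For the quantum algorithm, answer the oracle calls in part (b) with Shor's algorithm \cite{Sho97}.
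\end{proof}

\section{Verifying the Block Estimate}\label{app:block}
\begin{lemma}\label{l:ising}
There are absolute constants $\xi\in(0,1)\cap\mathbb Q$ and $\gamma\in(0,1/20]$ with the following property. Let $C$ be a connected graph with a homomorphism to $C_\kappa$, in which each vertex has at most its target degree. If $C$ is not an $8$-clique, then $\psi(C)\le e^{-\gamma|V(C)|}$.
\end{lemma}
\begin{proof}
Let $n=|V(C)|$. All implied constants are absolute. The high-temperature expansion writes $z(C)$ as the sum of $\prod_{e\in F}J_e$ over the edge sets $F$ in which all degrees are even. Each such set is an edge-disjoint union of cycles. Therefore
\[
\log z(C)\le\sum_{\text{cycles }O}\ \prod_{e\in O}J_e.
\]
A triangle has at most one center. It has weight $\xi^7$ if it has one and $\xi^9$ otherwise. For $\ell\geq4$ there are at most $8^\ell n$ cycles of length $\ell$, each of weight at most $\xi^{2\ell}$. So if $T$ counts the triangles with a center, then $\log z(C)\le\xi^7T+O(\xi^8n)$ for small $\xi$.

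The same expansion gives $z_0\ge1+21\xi^7$, and we have $\log\lambda=\xi^7/36+O(\xi^{14})$. Hence
\[
\log\psi(C)\le\xi^7\Bigl(T-20\,\mathrm{cen}(C)-\frac{n+|E(C)|}{36}\Bigr)+O(\xi^8n).
\]

Let $p$ be the number of $8$-cliques in $C$. Each has exactly one center and at least two inner vertices, so they are disjoint, as in the proof of Lemma~\ref{l:list}. A center has degree at most $7$. It lies in $21$ triangles if it belongs to an $8$-clique, and in at most $20$ otherwise. Thus $T-20\,\mathrm{cen}(C)\le p$.

Let $m$ count the vertices and edges that are not contained in an $8$-clique, so that $n+|E(C)|=36p+m$. Since $C$ is connected and is not an $8$-clique, each $8$-clique touches one of these edges, and each edge touches at most two cliques. It follows that $n\le16m$. We conclude that
\[
\log\psi(C)\le-\frac{\xi^7m}{36}+O(\xi^8n)\le-\frac{\xi^7n}{576}+O(\xi^8n).
\]
Take $\xi$ small and rational, and put $\gamma=\xi^7/1000$.
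\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:block}]
Let $r\in\{7,8\}$ and $j\ne r$. We have $g(r)\le4\Theta^{r^2}$. Bound $g(j)$ from below by its term $s=r+1$ if $j>r$, and by its term $s=r-1$ if $j<r$. Since $j\le9|j-r|$, this gives
\begin{equation}\label{e:deg}
\pi_r(j)\le4\,\Theta^{1-2|j-r|}\le4\,\Theta^{-|j-r|}\le4^{-9k|j-r|}\le4^{-kj}.
\end{equation}

Now let $C$ be an imperfect block with $n$ vertices. Call a vertex \emph{wrong} if its degree in $G$ differs from its target degree. Let $m$ be the sum of the degrees of the wrong vertices of $C$. Delete from $C$ all edges at wrong vertices. There are at most $m$ such edges, and each deletion lowers $\psi$ by a factor of at most $2$.

The function $\psi$ is multiplicative over the remaining components, and Lemma~\ref{l:ising} applies to each one that is not an $8$-clique. Because $C$ is imperfect, each remaining $8$-clique component touches a deleted edge. The other endpoint of that edge is wrong and is now isolated. So there are at most $m$ such components, and
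\[
\psi(C)\le2^me^{-\gamma(n-8m)}\le3^me^{-\gamma n}.
\]
Together with \eqref{e:deg} and $\pi_r(r)=1$, this gives
\[
w(C)\le(3/4)^{km}e^{-\gamma kn}\le e^{-\gamma k(n+m)}.
\]
Finally, $\sum_{v\in C}(1+\deg v)\le9n+m\le9(n+m)$.
\end{proof}

\end{document}
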